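\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,esint,dsfont}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\1}{\mathds{1}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\Lsc}{L^{\rm sc}}
\newcommand{\bU}{\overline{U}}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\VTr}{\underline{Tr}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{\textbf{The sharp periodic Lieb-Thirring inequality\\ below the exponent $3/2$}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that in every dimension $d\geq2$ there is an exponent $\gamma_d<3/2$ such that the best Lieb-Thirring constant, for finite as well as for periodic systems, is the semiclassical one for all $\gamma\geq\gamma_d$. In this range the inequality admits a gradient remainder, and its only periodic optimizers are the constant potentials. We also determine all the periodic optimizers in one dimension at $\gamma=3/2$: they are the potentials with no spectral gap at positive energy.
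\end{abstract}

\bigskip

Frank, Gontier and Lewin~\cite{FGL} observed that the Lieb-Thirring inequality~\cite{LT} extends to periodic potentials with the same best constant. They conjectured that this constant is always attained, either by a finite system or by a periodic one, and they found a family of non-constant periodic optimizers for $\gamma=3/2$ in one dimension. In higher dimensions the best constant has so far been known only for $\gamma\geq3/2$, by the theorem of Laptev and Weidl~\cite{LW}. In this paper we determine it for a range of exponents \emph{strictly below} $3/2$, in every dimension $d\geq2$, together with all the periodic optimizers. We then return to one dimension and complete the list of optimizers begun in~\cite{FGL}.

\section{The best constant and its periodic optimizers}\label{sec:main}

We start with the definitions. We only consider exponents $\gamma>1$, we abbreviate $\kappa:=\gamma+d/2$, and all potentials and vector fields are real. With $a_-=\max(0,-a)$, the Lieb-Thirring constant $L_{\gamma,d}$ is the smallest number such that
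\begin{equation}
\tr(-\Delta+V)_-^\gamma\leq L_{\gamma,d}\int_{\R^d}V_-^{\kappa}\qquad\text{for all }V\in L^\kappa(\R^d).
\label{eq:LT}
\end{equation}
If $V\in L^\kappa_{\rm loc}(\R^d)$ is periodic with respect to some lattice, with Brillouin zone $B$ and Bloch eigenvalues $\varepsilon_n(k)$, the trace per unit volume is
$$\VTr(-\Delta+V)_-^\gamma=\frac1{(2\pi)^d}\sum_{n\geq1}\int_B\varepsilon_n(k)_-^\gamma\,\rd k.$$
It is also the limit of the Dirichlet traces on large cubes, divided by their volume. We write $\fint$ for the mean over a unit cell. By~\cite[Thm.~1.1]{FGL}, $L_{\gamma,d}$ is also the best constant, over all lattices, in the inequality
\begin{equation}
\VTr(-\Delta+V)_-^\gamma\leq L_{\gamma,d}\fint V_-^{\kappa}.
\label{eq:LTper}
\end{equation}
A \emph{periodic optimizer} is a potential with $V_-\neq0$ for which~\eqref{eq:LTper} is an equality. Constant potentials show that
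$$L_{\gamma,d}\geq\Lsc_{\gamma,d}:=\frac1{(2\pi)^d}\int_{\R^d}(|p|^2-1)_-^\gamma\,\rd p.$$
Our main result is the following.

\begin{thm}[Sharp constant below $3/2$]\label{thm:main}
For every $d\geq2$ there exists $\gamma_d<3/2$ such that
$$L_{\gamma,d}=\Lsc_{\gamma,d}\qquad\text{for all }\gamma\geq\gamma_d.$$
For these exponents we have, more precisely,
\begin{equation}
\VTr\big(-\Delta+V+\dv A+20d\,|A|^2\big)_-^\gamma\leq\Lsc_{\gamma,d}\fint V_-^{\kappa}
\label{eq:main}
\end{equation}
for every periodic $V\in L^\kappa_{\rm loc}(\R^d)$ and every smooth vector field $A$ with the same periods. Moreover, the periodic optimizers of~\eqref{eq:LTper} are exactly the negative constants.
\end{thm}

Let us compare this with what was known. The equality $L_{\gamma,d}=\Lsc_{\gamma,d}$ for $\gamma\geq3/2$ is due to Lieb-Thirring~\cite{LT} and Aizenman-Lieb~\cite{AL} for $d=1$, and to Laptev-Weidl~\cite{LW} for $d\geq2$. In one dimension the threshold $3/2$ cannot be lowered. There the best constant for $1/2<\gamma<3/2$ is the one-bound-state constant, according to recent preprints of Read-Schulz~\cite{RS} for $\gamma=1$ and of OpenAI~\cite{OAI} in general. These results extend to matrix potentials. After lifting as in~\cite{LW}, they give
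$$L_{\gamma,d}\leq2\left(\frac{\gamma-1/2}{\gamma+1/2}\right)^{\gamma-1/2}\Lsc_{\gamma,d},\qquad1\leq\gamma<3/2,$$
with a factor which is always strictly larger than one. To our knowledge, $L_{\gamma,d}$ had not been determined for any pair with $d\geq2$ and $\gamma<3/2$; see for instance the introduction of~\cite{Baur}.

By~\cite{FGL2}, no potential with finitely many bound states is optimal when $d\geq2$ and $\gamma>1$. Theorem~\ref{thm:main} therefore proves~\cite[Conj.~1.2]{FGL} for $\gamma\geq\gamma_d$. It also shows that the solid phase found in~\cite[Thm.~2.1]{FGL} at $\gamma=3/2$ has no counterpart in higher dimensions, at or near this exponent. We have not computed $\gamma_d$, and the value given by our proof is presumably very close to $3/2$. In particular we do not reach the threshold $\gamma=1$ conjectured in~\cite{LT} for $d\geq3$, nor the value near $1.1654$ suggested by the simulations in~\cite{FGL} for $d=2$.

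Next, we collect two standard tools. The first is the Aizenman-Lieb argument~\cite{AL}. For $\gamma'>\gamma$ we have $E_-^{\gamma'}=c\int_0^\infty(E+\mu)_-^\gamma\mu^{\gamma'-\gamma-1}\rd\mu$. Hence an inequality such as~\eqref{eq:main}, applied to $V+\mu$ with $A$ fixed, implies the same inequality for all larger exponents.

The second is Peierls' inequality $\sum_i\langle\psi_i,H\psi_i\rangle_-^\gamma\leq\tr H_-^\gamma$ for orthonormal $\psi_i$, which we also use in each Bloch fibre. It implies that our traces are convex in the potential. It also implies that, for $H=-\Delta+V$ and $W$ bounded, both periodic,
\begin{equation}
\VTr(H+W)_-^\gamma\geq\VTr H_-^\gamma-\fint W\rho_H,\qquad\rho_H(x):=\gamma H_-^{\gamma-1}(x,x).
\label{eq:tangent}
\end{equation}
Combining this with~\eqref{eq:LTper} for $V\pm\epsilon W$ and letting $\epsilon\to0$, we see that every periodic optimizer satisfies
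\begin{equation}
\rho_H=\kappa L_{\gamma,d}V_-^{\kappa-1}.
\label{eq:EL}
\end{equation}
If $V$ is smooth and $H_-\neq0$, then $\rho_H$ is smooth and strictly positive. Indeed, only finitely many bands contribute, their Bloch functions are bounded in every $C^n$ by elliptic regularity, and the lowest Bloch function has no zero for small quasimomenta. The positivity argument also applies to $V\in L^2_{\rm loc}$ when $d=1$. For smooth $V$, we can use~\eqref{eq:tangent} in~\eqref{eq:main} and optimize over $A$. This explains the role of the vector field, since it gives
$$\VTr(-\Delta+V)_-^\gamma+\frac1{20d}\fint|\nabla\sqrt{\rho_H}|^2\leq\Lsc_{\gamma,d}\fint V_-^\kappa.$$

The proof of Theorem~\ref{thm:main} starts in Section~\ref{sec:remainder}, where we obtain such a remainder at $\gamma=3/2$. In Section~\ref{sec:lowering} we show that lowering the exponent by $\epsilon$ costs at most $o(1)$ times the same gradient term. This rests on a semiclassical estimate proved in Appendix~\ref{app}. The general plan of crossing a threshold by means of a remainder and of uniform semiclassics was used by Frank and Larson for Laplacians on convex domains, see~\cite[Sec.~2]{FL}.

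\section{A gradient remainder at $\gamma=3/2$}\label{sec:remainder}

The remainder comes from a one-dimensional inequality at the exponent $2$. Stubbe~\cite{Stubbe} deduced from the commutator inequality of Harrell and Stubbe~\cite{HS} that $\hbar^d\tr(-\hbar^2\Delta+V)_-^2$ increases as $\hbar$ decreases. We follow this idea, but we let $\hbar$ tend to zero at a speed which depends on the position.

\begin{thm}[Remainder in one dimension]\label{thm:1D}
For $\gamma\geq2$, $V\in C_c(\R)$ and $A\in C_c^\infty(\R)$, we have
$$\tr\big(-\partial_x^2+V+A'+10A^2\big)_-^\gamma\leq\Lsc_{\gamma,1}\int_\R V_-^{\gamma+1/2}.$$
\end{thm}

\begin{proof}
Since $V+\mu\geq-(V+\mu)_-\in C_c(\R)$ for $\mu\geq0$, the Aizenman-Lieb argument reduces the claim to $\gamma=2$. Choose $\varphi$ with $\varphi'=-16A$. For $t\geq0$ we define the following functions of $x$:
$$w=e^\varphi,\qquad s=tw,\qquad h=e^{-s},\qquad P=h^5,\qquad b=\sqrt{wP},$$
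$$Y=P\left[\Big(\frac54s-\frac1{16}\Big)\varphi''+\Big(\frac5{128}+\frac{45}{32}s-\frac{75}{16}s^2\Big)\varphi'^2\right].$$
The function $w$ is constant near $\pm\infty$, hence bounded above and below. We denote $t$-derivatives by a dot. Using $\dot s=w$ and $s'=s\varphi'$, we find
\begin{equation}
\dot Y+wY=wP\left[\Big(\frac32-5s\Big)\varphi''+\Big(\frac54-15s+\frac{75}4s^2\Big)\varphi'^2\right]=\frac12(Pw')'+(b^2)''-b'^2.
\label{eq:Y}
\end{equation}
Consider the operators $H_t=-\partial_xP\partial_x+hV+Y$. At $t=0$ we have $Y=A'+10A^2$, so that $H_0$ is the operator in the statement. We claim that $F(t)=\tr(H_t)_-^2$ is non-decreasing.

The negative eigenvalues $E_j$ of $H_t$ are simple, and their number is locally bounded in $t$. The real normalized eigenfunctions $\psi_j$ decay exponentially. Thus $F$ is locally Lipschitz and $\dot F=2\sum_jE_j\dot E_j$ almost everywhere, with
$$\dot E_j=\int_\R-5wP\psi_j'^2+(\dot Y-whV)\psi_j^2.$$
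Testing the eigenvalue equation against $w\psi_j$ gives
$$\int_\R wP\psi_j'^2+\Big(whV+wY-\frac12(Pw')'\Big)\psi_j^2=E_j\int_\R w\psi_j^2.$$
We use this to eliminate $V$ and obtain, by~\eqref{eq:Y},
\begin{equation}
\dot E_j=|E_j|\int_\R w\psi_j^2-\int_\R\Big(4b^2\psi_j'^2+\big(b'^2-(b^2)''\big)\psi_j^2\Big)=|E_j|\int_\R w\psi_j^2-\|2b\psi_j'+b'\psi_j\|^2.
\label{eq:Edot}
\end{equation}
Now let $g$ be a primitive of $b/P$. Then
$$(H_t-E_j)g\psi_j=-2b\psi_j'-b'\psi_j,\qquad\langle g\psi_j,(H_t-E_j)g\psi_j\rangle=\int_\R Pg'^2\psi_j^2=\int_\R w\psi_j^2.$$
Hence~\eqref{eq:Edot} reads $\dot E_j=-\langle H_tg\psi_j,(H_t-E_j)g\psi_j\rangle$. The spectrum of $H_t$ in $[0,\infty)$ contributes a non-negative amount to this scalar product. Dropping it as in~\cite{HS}, we get
$$\dot F\geq2\sum_{j,k}E_jE_k(E_j-E_k)\langle\psi_k,g\psi_j\rangle^2=0,$$
where the sum vanishes by antisymmetry. This proves the claim.

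Finally, in the variable $y=\int P^{-1/2}\rd x$, the operator $-\partial_xP\partial_x$ is unitarily equivalent to $-\partial_y^2+Z$ with $Z=P''/4-P'^2/(16P)$. Both $Y$ and $Z$ vanish outside the support of $A$ and are bounded by $C(1+t)^2h^5$. From the known equality $L_{2,1}=\Lsc_{2,1}$ we infer that
$$F(0)\leq F(t)\leq\Lsc_{2,1}\int_\R(hV+Y+Z)_-^{5/2}\,\frac{\rd x}{h^{5/2}}=\Lsc_{2,1}\int_\R\Big(V+\frac{Y+Z}h\Big)_-^{5/2}\rd x.$$
The last integral tends to $\int V_-^{5/2}$ as $t\to\infty$.
\end{proof}

After lifting in $d-1$ variables, the exponent $3/2$ becomes $1+d/2$. This is at least $2$ precisely when $d\geq2$.

\begin{thm}[Remainder in the Laptev-Weidl inequality]\label{thm:32}
Let $d\geq2$. For smooth $V$ and $A$, periodic with respect to a common lattice, we have
$$\VTr\big(-\Delta+V+\dv A+10d\,|A|^2\big)_-^{3/2}\leq\Lsc_{3/2,d}\fint V_-^{(3+d)/2}.$$
\end{thm}

\begin{proof}
We use the operator-valued inequality of~\cite{LW}. It states that
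$$\tr(-\Delta\otimes1-W)_-^{3/2}\leq\Lsc_{3/2,n}\int_{\R^n}\tr W(x)^{(3+n)/2}\,\rd x$$
for any measurable family of non-negative compact operators $W(x)$ on a separable Hilbert space for which the right side is finite.

First take $V$ and $A$ smooth and compactly supported, instead of periodic. Set $Y_i=d\,\partial_iA_i+10d^2A_i^2$, and let $x'\in\R^{d-1}$ denote the variables other than $x_i$. Let $W(x')$ be the negative part of the operator $-\partial_i^2+V+Y_i$ on $L^2(\R)$. Then $-\Delta+V+Y_i\geq-\Delta_{x'}\otimes1-W$. The above inequality and Theorem~\ref{thm:1D} give
$$\tr(-\Delta+V+Y_i)_-^{3/2}\leq\Lsc_{3/2,d-1}\Lsc_{1+d/2,1}\int_{\R^d}V_-^{(3+d)/2}=\Lsc_{3/2,d}\int_{\R^d}V_-^{(3+d)/2}.$$
By convexity we may replace $Y_i$ by $d^{-1}\sum_iY_i=\dv A+10d|A|^2$.

In the periodic case we apply this to $\theta V$ and $\theta A$, where the smooth cut-off $0\leq\theta\leq1$ equals $1$ on a cube and vanishes at distance larger than $1$ from it. By the min-max principle this bounds the Dirichlet trace on the cube. We divide by the volume and let the cube grow.
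\end{proof}

\section{Lowering the exponent}\label{sec:lowering}

Our second ingredient compares the trace with its semiclassical value, for potentials which stay between two positive constants.

\begin{thm}[Semiclassics with a quadratic gradient error]\label{thm:sc}
Let $K\geq1$. Let $U$, $A$ and $Q$ be smooth and periodic with respect to a common lattice, with $1\leq U\leq K$ and $Q\geq2|A|^2$. Set
$$H=-\Delta-U+\dv A+Q,\qquad D(\gamma)=\VTr H_-^\gamma-\Lsc_{\gamma,d}\fint U^{\gamma+d/2},\qquad\cG=\fint\big(|\nabla U|^2+Q\big).$$
Then $|D(\gamma)|+|D'(\gamma)|\leq C\cG$ for $5/4\leq\gamma\leq3/2$, where $C$ depends only on $d$ and $K$.
\end{thm}

The proof is given in Appendix~\ref{app}. Related bounds for the kinetic energy, that is, at $\gamma=1$, have a factor $1\pm\epsilon$ in front of the main term and a gradient term which blows up as $\epsilon\to0$~\cite{Nam,LLS,SS}. Here we need the exact main term. Around a constant potential, non-perturbative bounds with a quadratic error were obtained in~\cite{FLLS}.

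The constant in Theorem~\ref{thm:sc} depends on $K$, whereas a general potential involves arbitrarily many scales. We will therefore cut it into pieces, according to the value of the logarithm of its density.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Until the end of Step 3 we take $\gamma\in[5/4,3/2]$, and we write $L=\Lsc_{\gamma,d}$ and $\Lambda=10d$. All constants are uniform in $\gamma$ and in the lattice.

\medskip\noindent\textbf{Step 1. Densities of bounded range.}
For smooth periodic functions $\sigma$ and $q\geq0$, we define $U[\sigma]>0$ by $\kappa L\,U[\sigma]^{\kappa-1}=e^\sigma$ and set
$$W[\sigma]=-U[\sigma]+\frac{\Delta\sigma}{2\Lambda}+\frac{|\nabla\sigma|^2}{4\Lambda},\qquad D[\sigma,q]=\VTr\big(-\Delta+W[\sigma]+q\big)_-^\gamma-L\fint U[\sigma]^\kappa.$$
We claim that if $\max\sigma-\min\sigma\leq M$, then
\begin{equation}
|D[\sigma,q]|\leq C_M\fint e^\sigma\big(|\nabla\sigma|^2+q\big),\qquad D[\sigma,0]\leq C_M\Big(\frac32-\gamma\Big)\fint e^\sigma|\nabla\sigma|^2.
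\label{eq:bounded}
\end{equation}
Indeed, the operator has the form $-\Delta-U+\dv A+Q$ with $U=U[\sigma]$, $A=\nabla\sigma/(2\Lambda)$ and $Q=\Lambda|A|^2+q$. Let $\lambda=\min U$. We pass to the variable $\sqrt\lambda\,x$ and divide the operator by $\lambda$. This replaces $(U,A,Q)$ by $(U/\lambda,A/\sqrt\lambda,Q/\lambda)$. Since $\kappa-1\geq1$, Theorem~\ref{thm:sc} applies to the rescaled operator with $K=e^M$. The corresponding quantities satisfy
$$\lambda^\kappa D(\gamma)=D[\sigma,q],\qquad\lambda^\kappa\cG=\lambda^{\kappa-1}\fint\big(\lambda^{-2}|\nabla U|^2+Q\big)\leq C_M\fint e^\sigma\big(|\nabla\sigma|^2+q\big).$$
The first bound in~\eqref{eq:bounded} follows. If $q=0$, then $D(3/2)\leq0$ by Theorem~\ref{thm:32}. Integrating $D'$ from $\gamma$ to $3/2$, with the operator kept fixed, gives the second bound.

\medskip\noindent\textbf{Step 2. Cutting a general density.}
Let $\rho>0$ be smooth and periodic. Set $s=\log\rho$ and $\cI=\fint\rho|\nabla s|^2$. Let $N\geq4$, $t_n=t_0+nN$ and
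$$I_n=[t_n,t_{n+1}+1],\qquad J_n=I_{n-1}\cap I_n=[t_n,t_n+1].$$
By averaging over $t_0$, we can choose it so that
\begin{equation}
\sum_{n\in\Z}\fint\rho|\nabla s|^2\,\1(t_n-1\leq s\leq t_n+2)\leq\frac3N\,\cI.
\label{eq:offset}
\end{equation}
After shifting $t_0$ by a multiple of $N$, we have $t_0+1<s<t_{m+1}$ everywhere, for some $m\geq1$.

Fix a smooth function $\beta$ with $0\leq\beta'\leq1$, such that $\beta(t)=t$ for $t\leq0$ and $\beta$ is constant on $[1,\infty)$. For an interval $I=[a,b]$ we define the smooth truncation
$$s_I=\begin{cases}a-\beta(a-s)&\text{where }s\leq a,\\ s&\text{where }a\leq s\leq b,\\ b+\beta(s-b)&\text{where }s\geq b.\end{cases}$$
It takes its values in $[a-1,b+1]$ and satisfies
\begin{equation}
e^{s_I}|\nabla s_I|^2\leq e\,\rho|\nabla s|^2\,\1(a-1\leq s\leq b+1).
\label{eq:trunc}
\end{equation}
Fix also a smooth function $\alpha$ equal to $0$ on $(-\infty,0]$ and to $\pi/2$ on $[1,\infty)$, and let $\alpha_n=\alpha(s-t_n)$. With $e_0,\dots,e_m$ the canonical basis of $\R^{m+1}$, we introduce the periodic vector-valued functions
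$$v=\sum_{n=0}^m\sin\alpha_n\cos\alpha_{n+1}\,e_n,\qquad v_k=\cos\alpha_k\,e_k-\sin\alpha_k\,e_{k-1}\quad(1\leq k\leq m).$$
Near each point there is an index $k\in\{1,\dots,m\}$ such that $\alpha_n=\pi/2$ for $n<k$ and $\alpha_n=0$ for $n>k$. There $v_n=-e_{n-1}$ for $n<k$, $v_n=e_n$ for $n>k$, and $(v,v_k)$ is the rotation of $(e_{k-1},e_k)$ by the angle $\alpha_k$. Thus $(v,v_1,\dots,v_m)$ is an orthonormal basis at every point, and
$$q_k:=|\nabla v_k|^2=|\nabla\alpha_k|^2\leq C|\nabla s|^2\1(s\in J_k),\qquad q:=|\nabla v|^2=\sum_{k=1}^mq_k.$$

By construction, $s_{I_n}=s$ on the open set where $v\cdot e_n\neq0$, and $s_{I_n}=s_{J_k}$ on the open set where $v_k\cdot e_n\neq0$. Consider the operator $\bigoplus_{n=0}^m(-\Delta+W[s_{I_n}])$. As in the IMS formula, its quadratic form at $\psi v$, for a scalar function $\psi$, is that of $-\Delta+W[s]+q$ at $\psi$. Similarly, its form at $\psi v_k$ is that of $-\Delta+W[s_{J_k}]+q_k$ at $\psi$. In each Bloch fibre we multiply the eigenfunctions of these $m+1$ scalar operators by $v,v_1,\dots,v_m$, respectively. This produces an orthonormal family, and Peierls' inequality gives
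$$\VTr\big(-\Delta+W[s]+q\big)_-^\gamma+\sum_{k=1}^m\VTr\big(-\Delta+W[s_{J_k}]+q_k\big)_-^\gamma\leq\sum_{n=0}^m\VTr\big(-\Delta+W[s_{I_n}]\big)_-^\gamma.$$
Computing the trace of the diagonal matrix with entries $U[s_{I_n}]^\kappa$ in the basis $(v,v_1,\dots,v_m)$, we also find
$$U[s]^\kappa+\sum_{k=1}^mU[s_{J_k}]^\kappa=\sum_{n=0}^mU[s_{I_n}]^\kappa.$$
Therefore
$$D[s,q]\leq\sum_{n=0}^mD[s_{I_n},0]-\sum_{k=1}^mD[s_{J_k},q_k].$$
In the first sum we use the second bound of~\eqref{eq:bounded} with $M=N+3$, together with~\eqref{eq:trunc}. Note that no number lies in more than two of the intervals $[t_n-1,t_{n+1}+2]$. In the second sum we use the first bound of~\eqref{eq:bounded} with $M=3$, together with~\eqref{eq:trunc} and~\eqref{eq:offset}. The term $\fint\rho q$ is also controlled by~\eqref{eq:offset}. We obtain
$$D[s,q]+\fint\rho q\leq\left(C'_N\Big(\frac32-\gamma\Big)+\frac{C'}N\right)\cI,$$
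where $C'$ depends only on $d$, and $C'_N$ only on $d$ and $N$. We first fix $N$ such that $C'/N\leq1/(16\Lambda)$. We then fix $\gamma_d\in[5/4,3/2)$ such that $C_N'(3/2-\gamma_d)\leq1/(16\Lambda)$. For $\gamma=\gamma_d$ we have thus shown that
\begin{equation}
\VTr\big(-\Delta+W[s]+q\big)_-^\gamma+\fint\rho q\leq L\fint U[s]^\kappa+\frac{\cI}{8\Lambda}.
\label{eq:key}
\end{equation}

\medskip\noindent\textbf{Step 3. Proof of~\eqref{eq:main}.}
Let $\gamma=\gamma_d$ and $H=-\Delta+V+\dv A+2\Lambda|A|^2$, first with $V$ smooth. We may assume $H_-\neq0$, and we apply Step 2 to $\rho=\rho_H$. By~\eqref{eq:tangent},
$$\VTr H_-^\gamma\leq\VTr\big(-\Delta+W[s]+q\big)_-^\gamma+\fint\rho\big(W[s]+q-V-\dv A-2\Lambda|A|^2\big).$$
Integrating by parts, we have
$$\fint\rho W[s]=-\fint\rho U[s]-\frac{\cI}{4\Lambda},\qquad-\fint\rho\big(\dv A+2\Lambda|A|^2\big)=\fint\rho\big(A\cdot\nabla s-2\Lambda|A|^2\big)\leq\frac{\cI}{8\Lambda}.$$
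When we insert~\eqref{eq:key}, the three multiples of $\cI$ cancel. Since $\rho=\kappa LU[s]^{\kappa-1}$, we are left with
$$\VTr H_-^\gamma\leq L\fint\Big(U[s]^\kappa+\kappa U[s]^{\kappa-1}\big(V_--U[s]\big)\Big)\leq L\fint V_-^\kappa,$$
by convexity.

For general $V$, we approximate it in $L^\kappa_{\rm loc}$ by smooth periodic potentials. The Bloch eigenvalues converge because $\kappa>d/2$, and Fatou's lemma gives~\eqref{eq:main}. The Aizenman-Lieb argument extends~\eqref{eq:main} to all $\gamma\geq\gamma_d$. Taking $A=0$ and recalling that~\eqref{eq:LT} and~\eqref{eq:LTper} have the same best constant, we conclude that $L_{\gamma,d}=\Lsc_{\gamma,d}$.

\medskip\noindent\textbf{Step 4. Optimizers.}
Let $\gamma\geq\gamma_d$. Negative constants are optimizers by the definition of $\Lsc_{\gamma,d}$. Conversely, let $V$ be a periodic optimizer and $H=-\Delta+V$. By~\eqref{eq:main} and~\eqref{eq:tangent}, we have $\fint\rho_H(\dv A+20d|A|^2)\geq0$ for all smooth periodic $A$. Replacing $A$ by $\pm\epsilon A$ and letting $\epsilon\to0$ shows that $\rho_H$ is constant. By~\eqref{eq:EL}, so is $V_-$. Since $V_-\neq0$, the potential $V$ is a negative constant.
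\end{proof}

\section{All periodic optimizers in one dimension at $\gamma=3/2$}

For $d=1$ we have $L_{3/2,1}=3/16$ and the situation is very different. It was shown in~\cite[Thm.~2.1]{FGL}, by a computation with elliptic functions, that the Lam\'e potential with spectrum $[-1,-k^2]\cup[0,\infty)$ is an optimizer for every $0<k<1$. In fact, only the presence of the half-line matters.

\begin{thm}[Classification in one dimension]\label{thm:class}
Let $d=1$ and $\gamma=3/2$. A periodic potential $V\in L^2_{\rm loc}(\R)$ with $V_-\neq0$ is an optimizer of~\eqref{eq:LTper} if and only if the spectrum of $H=-\partial_x^2+V$ contains $[0,\infty)$.
\end{thm}

Thus every periodic optimizer has finitely many gaps, and every periodic finite-gap potential becomes an optimizer after subtraction of a large enough constant. Together with Theorem~\ref{thm:main}, this describes the periodic optimizers at $\gamma=3/2$ in all dimensions. For the finite-rank inequality on the line, the optimizers are the KdV solitons~\cite{FGL3}. As in that case, the proof uses a trace formula of Zakharov-Faddeev type~\cite{ZF}. Such formulas are classical for Hill operators~\cite{MO,Kor}, and we include a short derivation of the one we need.

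\begin{proof}
Let $\lambda(E)\geq0$ be the Lyapunov exponent of $H$, which vanishes exactly on the spectrum, and let $N(E)$ be the integrated density of states. For $\operatorname{Im}z>0$, let $k=\sqrt{-z}$ with $\operatorname{Re}k>0$. Recall~\cite{MO} that the Floquet exponent $w(z)$ of the growing solution of $H\psi=z\psi$ is analytic in the upper half-plane and continuous on its closure. It satisfies $w(z)=O(1+|k|)$ and $w(E)=\lambda(E)-i\pi N(E)$ for $E\in\R$. Hence the function $F(z)=kw(z)+z-\frac12\fint V$ satisfies
$$-\operatorname{Im}F(E)=\begin{cases}\pi\sqrt{|E|}\,N(E)&\text{for }E<0,\\ \sqrt E\,\lambda(E)&\text{for }E>0.\end{cases}$$

For large $|k|$ with $|\arg k|\leq\pi/4$, the growing solution is $\exp\int(k+u)$, where $u$ is periodic and solves $u'+2ku+u^2=V$. Indeed, on periodic functions the operator $(\partial_x+2k)^{-1}$ has norm $O(|k|^{-1})$ on $L^2$ and on $L^\infty$, and norm $O(|k|^{-1/2})$ from $L^2$ to $L^\infty$. The contraction principle thus provides a solution with $\|u\|_\infty=O(|k|^{-1/2})$, and then $2ku\to V$ in $L^2$. We have $w=k+\fint u$, first for real $k$ and then by continuity. Averaging the equation for $u$ gives
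$$F(z)=-\frac12\fint u^2=\frac1{8z}\Big(\fint V^2+o(1)\Big)\qquad\text{as }z\to i\infty.$$
The Phragm\'en-Lindel\"of principle, applied in the two quadrants and then in the half-plane, shows that $\operatorname{Im}F\leq0$. So $-F$ is a Herglotz function, whose measure $-\pi^{-1}\operatorname{Im}F(E)\,\rd E$ has total mass $\frac18\fint V^2$. Since $\int_{-\infty}^0\sqrt{|E|}\,N(E)\,\rd E=\frac23\VTr H_-^{3/2}$, this means that
\begin{equation}
\VTr H_-^{3/2}+\frac3{2\pi}\int_0^\infty\sqrt E\,\lambda(E)\,\rd E=\frac3{16}\fint V^2.
\label{eq:trace}
\end{equation}

If the spectrum contains $[0,\infty)$, then~\eqref{eq:trace} gives $\VTr H_-^{3/2}\geq\frac3{16}\fint V_-^2$, and $V$ is an optimizer. Conversely, if $V$ is an optimizer, then $H_-\neq0$ and hence $\rho_H>0$. By~\eqref{eq:EL} we have $V<0$ almost everywhere. Now~\eqref{eq:trace} forces $\lambda$ to vanish on $[0,\infty)$.
\end{proof}

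\appendix
\section{Proof of the semiclassical estimate}\label{app}

This appendix contains the proof of Theorem~\ref{thm:sc}. The difficulty is that $E_-^\gamma$ is not twice differentiable at $0$, while we have no bound on the density of states of $H$ there. We localize in momentum and compare $H$, in each small ball, with an operator under which all waves travel in nearly the same direction. Such an operator has a bounded local density of states, whatever the potential.

Constants depend only on $d$, $K$ and on fixed cut-off functions. We write $p=-i\nabla$ and $\langle y\rangle=(1+|y|^2)^{1/2}$. A function $\xi\in C_c^\infty(\R^d)$ is identified with the operator $\xi(p)$. We denote its convolution kernel by $\check\xi$ and set $\xi_x=\check\xi(\cdot-x)$.

\subsection{The comparison operators}

Fix $\eta\in C_c^\infty(B(0,2))$ with $0\leq\eta\leq1$ and $\eta=1$ on $B(0,1)$. Let $R(p)=|p|^2\eta(p/r)$. The integral $\int|z||\check R(z)|\,\rd z$ is proportional to $r$, and we choose $r$ so that it is at most $1/16$. Next, we choose points $p_1,\dots,p_J$ with $|p_j|\geq1/8$ and smooth non-negative functions such that
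$$\chi_0^2+\chi_1^2+\cdots+\chi_J^2+\chi_\infty^2=1.$$
Here $\chi_0$ is supported in $B(0,1/4)$, $\chi_j$ in $B(p_j,r)$ for $1\leq j\leq J$, and $\chi_\infty$ in $\{|p|^2\geq8K+8\}$. We define
$$a_0(p)=|p|^2\eta(4p),\qquad a_j(p)=2p_j\cdot p-|p_j|^2+R(p-p_j)\quad(1\leq j\leq J).$$
Then $a_j(p)=|p|^2$ on the support of $\chi_j$, and $0\leq a_0\leq1/4$. The following lemma is proved with the exponential weights of Combes and Thomas~\cite{CT}.

\begin{lem}[No return]\label{lem:return}
Let $\xi\in C_c^\infty(\R^d)$, $x\in\R^d$, $n\in\{0,1,2\}$ and $M=d+2$. Let $u_0,\dots,u_n$ be bounded real functions, and let $w_1,\dots,w_n$ satisfy $|w_i(y)|\leq\langle y-x\rangle^M$. Let $t_0,\dots,t_n$ be all non-negative or all non-positive, with sum $t$. Then
$$\Big|\big\langle\xi_x,e^{-it_0(a_j-u_0)}w_1e^{-it_1(a_j-u_1)}\cdots w_ne^{-it_n(a_j-u_n)}\xi_x\big\rangle\Big|\leq\begin{cases}C\langle t\rangle^{3M}&\text{if }j=0,\\ C_k\langle t\rangle^{-k}\text{ for all }k&\text{if }j\geq1.\end{cases}$$
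The constants do not depend on $x$, the $u_i$ or the $w_i$.
\end{lem}

\begin{proof}
We may take $x=0$. All the derivatives of $a_j$ of order at least one are bounded, and $u_i$ commutes with the position $y$. Commuting powers of $y$ through the propagator by Duhamel's formula, we get by induction
$$\big\|\langle y\rangle^ke^{-i\tau(a_j-u_i)}\langle y\rangle^{-k}\big\|\leq C_k\langle\tau\rangle^k.$$
This gives the polynomial bound, for every $j$.

Now let $j\geq1$ and $t\geq1$, and set $\omega=p_j/|p_j|$ and $\ell=\sqrt t$. (For $t\leq-1$ one uses $-\omega$ instead.) We make three replacements, each at a cost $O(t^{-k})$ for all $k$.

First, we restrict each $w_i$ to $\{|y|\leq t^3\}$. The discarded part is at most $t^{-3k}\langle y\rangle^{M+k}$, so it contributes $O(t^{3M-k})$ by the weighted bound. The $w_i$ are now bounded by $Ct^{3M}$. Second, we restrict $\check\xi$ to $\{|y|\leq\ell\}$. Third, we restrict the convolution kernel of $R(p-p_j)$ to $\{|z|\leq\ell\}$. The last two steps are allowed because $\check\xi$ and $\check R$ are Schwartz functions. Let $\tilde a$ be the self-adjoint operator which replaces $a_j$.

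Conjugation by $e^{-\omega\cdot y/\ell}$ leaves the $u_i$ and $w_i$ unchanged and adds $-2i|p_j|/\ell$ to $2p_j\cdot p$. It changes the truncated convolution by an operator of norm at most
$$\int_{|z|\leq\ell}\big(e^{|z|/\ell}-1\big)|\check R(z)|\,\rd z\leq\frac1{8\ell}\leq\frac{|p_j|}\ell.$$
The conjugation can be carried out term by term in the Dyson series around the translation group $e^{-2i\tau p_j\cdot p}$, on compactly supported functions. We obtain
$$\big\|e^{-\omega\cdot y/\ell}e^{-i\tau(\tilde a-u_i)}e^{\omega\cdot y/\ell}\big\|\leq e^{-\tau|p_j|/\ell}\qquad\text{for }\tau\geq0.$$
The weights $e^{\pm\omega\cdot y/\ell}$ are at most $e$ on $\{|y|\leq\ell\}$. The modified scalar product is therefore bounded by $Ct^{6M}e^{-\sqrt t/8}$.
\end{proof}

Fix an even Schwartz function $\phi\geq0$ with $\int\phi=1$ and with a compactly supported Fourier transform. We set
$$\bU=\phi*U,\qquad H_j=a_j(p)-\bU,\qquad w_x(y)=\bU(y)-\bU(x).$$
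Then $1\leq\bU\leq K$ and $\fint|\nabla\bU|^2\leq\cG$. The Fourier multiplier of $U\mapsto U-\bU$ is bounded by $C\min(|p|,|p|^2)$. Hence, for every smooth periodic $g$,
\begin{equation}
\fint|U-\bU|^2\leq C\cG,\qquad\Big|\fint g\,(U-\bU)\Big|^2\leq C\cG\fint|\nabla g|^2.
\label{eq:mollify}
\end{equation}
Moreover, with $m(x)=\int\langle z\rangle^{-d-1}|\nabla U(x+z)|\,\rd z$, we have
\begin{equation}
|\nabla\bU(y)|+|w_x(y)|\leq Cm(x)\langle y-x\rangle^{d+2},\qquad\fint m^2\leq C\cG.
\label{eq:m}
\end{equation}
The spectrum of $H_0$ lies in $[-K,-3/4]$. For $j\geq1$, Lemma~\ref{lem:return} with $n=0$ says that the spectral measure of $H_j$ in the state $\xi_x$ has an integrable Fourier transform. Thus, for all Borel sets $I$ and all $x$,
\begin{equation}
\|\1_I(H_j)\xi_x\|^2\leq C_\xi|I|\qquad(1\leq j\leq J).
\label{eq:dos}
\end{equation}

Let $f(E)$ be either $E_-^\gamma$ or its $\gamma$-derivative $E_-^\gamma\log E_-$, multiplied by a fixed smooth function equal to $1$ on $[-K,\infty)$ and to $0$ on $(-\infty,-K-1]$. Uniformly in $\gamma\in[5/4,3/2]$, we have
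\begin{equation}
f\in C^1_c(\R),\qquad|f^{(n)}(E)|\leq C_n|E|^{9/8-n}\quad\text{for }E\neq0,\ n\geq0.
\label{eq:f}
\end{equation}
A dyadic decomposition around $0$ shows that the Fourier transforms of $f$ and $f'$ are bounded in $L^1(\R)$. For $v\in[1,K]$ we define
$$\Phi_j(v)=\int_{\R^d}\chi_j(p)^2f(|p|^2-v)\,\frac{\rd p}{(2\pi)^d},\qquad\Phi=\sum_{j=0}^J\Phi_j.$$
Since $f(|p|^2-v)$ vanishes on the support of $\chi_\infty$, the function $\Phi(v)$ equals $\Lsc_{\gamma,d}v^{\gamma+d/2}$ or its $\gamma$-derivative. Our task is to show that $\VTr f(H)=\fint\Phi(U)+O(\cG)$. Taylor's formula and~\eqref{eq:mollify} with $g=\Phi'(\bU)$ give $\fint\Phi(U)=\fint\Phi(\bU)+O(\cG)$. It therefore suffices to prove that
\begin{equation}
\VTr\chi_jf(H)\chi_j=\fint\Phi_j(\bU)+O(\cG)\quad(0\leq j\leq J),\qquad\VTr\chi_\infty f(H)\chi_\infty=O(\cG).
\label{eq:goal}
\end{equation}
We first treat the comparison operators.

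\begin{lem}[Expansion for $H_j$]\label{lem:local}
Let $0\leq j\leq J$, $\chi=\chi_j$ and $\varrho(x)=\langle\chi_x,f'(H_j)\chi_x\rangle$. Then
\begin{align}
\fint\langle\chi_x,f(H_j)\chi_x\rangle\,\rd x&=\fint\Phi_j(\bU)+O(\cG),\label{eq:a}\\
\fint\langle\chi_x,f'(H_j)w_x\chi_x\rangle\,\rd x&=O(\cG),\label{eq:b}\\
\|\varrho\|_\infty\leq C,\qquad\fint|\nabla\varrho|^2&\leq C\cG.\label{eq:c}
\end{align}
\end{lem}

\begin{proof}
We write $f$ and $f'$ as Fourier integrals and prove the corresponding estimates for the function $e^{-itE}$. If $j\geq1$, it is enough that the constants be bounded in $t$. If $j=0$, only energies in $[-K,-3/4]$ occur. There $f$ agrees with a function bounded in $C_c^\infty$, so constants growing polynomially in $t$ are allowed. In both cases, any power of $\langle t\rangle$ times the bound of Lemma~\ref{lem:return} is admissible.

For fixed $x$ we have $H_j=(a_j-\bU(x))-w_x$. We expand $\langle\chi_x,e^{-itH_j}\chi_x\rangle$ to first order in $w_x$ by Duhamel's formula. The term of order zero yields $\Phi_j(\bU(x))$. The remainder is a double time integral with two factors $w_x$. By~\eqref{eq:m} and Lemma~\ref{lem:return}, it is at most $m(x)^2$ times an admissible constant. After a translation by $x$, the term of order one equals
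$$e^{it\bU(x)}\,T_t\big(\bU(x+\cdot)-\bU(x)\big),\qquad\text{where}\quad T_t(w)=i\int_0^t\big\langle\check\chi,e^{-i(t-\tau)a_j}\,w\,e^{-i\tau a_j}\check\chi\big\rangle\,\rd\tau.$$
The linear functional $T_t$ does not depend on $x$. The mean of this term is thus $T_t(\tilde w_t)$, with
$$\tilde w_t(y)=\fint e^{it\bU(x)}\big(\bU(x+y)-\bU(x)\big)\,\rd x.$$
If $G$ is a primitive of $v\mapsto e^{itv}$, then $G(\bU(x+y))-G(\bU(x))$ has mean zero in $x$. Taylor's formula therefore gives
$$|\tilde w_t(y)|\leq\frac{|t|}2\fint|\bU(x+y)-\bU(x)|^2\,\rd x\leq\frac{|t|}2|y|^2\cG.$$
By Lemma~\ref{lem:return}, $|T_t(\tilde w_t)|$ is at most $\cG$ times an admissible constant. This proves~\eqref{eq:a}.

For~\eqref{eq:b} we expand $\langle\chi_x,e^{-itH_j}w_x\chi_x\rangle$ to order zero only. The leading term has mean $\langle\check\chi,e^{-ita_j}\tilde w_t\check\chi\rangle$, and the remainder contains two factors $w_x$. Both are estimated as before.

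For~\eqref{eq:c} we write $\langle\chi_x,e^{-itH_j}\chi_x\rangle=\langle\check\chi,e^{-it(a_j-\bU(x+\cdot))}\check\chi\rangle$, which is bounded. Differentiating in $x$ inserts one factor $\nabla\bU(x+\cdot)$. Hence $|\nabla\varrho|\leq Cm$, by~\eqref{eq:m} and Lemma~\ref{lem:return}.
\end{proof}

\subsection{Comparison with the Schr\"odinger operator}

We work in the Hilbert space of periodic operators with finite Hilbert-Schmidt norm per unit volume,
$$\|B\|_2^2=\VTr B^*B=\fint\Big(\int_{\R^d}|B(y,x)|^2\,\rd y\Big)\rd x.$$
For a bounded periodic operator $T$, a periodic function $b$ and $\xi\in C_c^\infty(\R^d)$, we have
\begin{equation}
\|T\xi b\|_2^2=\fint|b(x)|^2\,\|T\xi_x\|^2\,\rd x.
\label{eq:HS}
\end{equation}
Let $Y=\dv A+Q$. From $2|A||\psi||\nabla\psi|\leq\frac23|\nabla\psi|^2+\frac34Q|\psi|^2$ we deduce that
\begin{equation}
H\geq\tfrac14(|p|^2+Q)-K.
\label{eq:form}
\end{equation}
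With $S=(H+K+1)^{-1/2}$, the operators $S$, $\partial_lS$ and $\sqrt Q\,S$ thus have norm at most $2$. We will use the two identities
\begin{equation}
\begin{aligned}
\xi YS&=\sum_{l=1}^d\Big((\xi\partial_l)A_lS-\xi A_l(\partial_lS)\Big)+\xi\sqrt Q\,\big(\sqrt Q\,S\big),\\
[\xi,\bU]&=\int_{\R^d}\check\xi(y)\,\zeta\,\big(\bU(\cdot-y)-\bU\big)\,e^{-iy\cdot p}\,\rd y.
\end{aligned}
\label{eq:factor}
\end{equation}
Here $\zeta=\zeta(p)$ is a function in $C_c^\infty$ which equals $1$ on a large ball. It can be inserted because the Fourier transform of $\phi$ has compact support. Each term in~\eqref{eq:factor} is the product of a $C_c^\infty$ function of $p$, a periodic function, and a bounded operator. The periodic function has mean square at most $\cG$ in the first line and at most $|y|^2\cG$ in the second.

\paragraph{Bounded momenta.}
Let $0\leq j\leq J$ and $\chi=\chi_j$. Since $a_j=|p|^2$ on the support of $\chi$, we have
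$$B:=\chi H-H_j\chi=\chi\,(Y+\bU-U)-[\chi,\bU].$$
Left multiplication by $H_j$ and right multiplication by $H$ are commuting self-adjoint operators on our Hilbert space, and $\chi$ lies in the domain of both. Let $\mu$ be their joint spectral measure in the vector $\chi$, that is, $\mu(I'\times I)=\|\1_{I'}(H_j)\chi\1_I(H)\|_2^2$. Then
\begin{multline}
\VTr\chi f(H)\chi=\VTr\chi f(H_j)\chi+\VTr\chi f'(H_j)B\\
+\iint\big(f(E)-f(E')-f'(E')(E-E')\big)\,\rd\mu(E',E).
\label{eq:taylor}
\end{multline}
The first term on the right is given by~\eqref{eq:a}. The kernel of $B$ is $B(\cdot,x)=\big((Y+\bU-U)(x)+w_x\big)\chi_x$. The second term therefore equals
$$\fint\Big(-A\cdot\nabla\varrho+Q\varrho+(\bU-U)\varrho\Big)+\fint\langle\chi_x,f'(H_j)w_x\chi_x\rangle\,\rd x.$$
This is $O(\cG)$ by~\eqref{eq:b},~\eqref{eq:c} and~\eqref{eq:mollify}.

We turn to the last term in~\eqref{eq:taylor}. Distinguishing whether $|E-E'|\leq|E'|/2$ or not, we deduce from~\eqref{eq:f} that $|f'(E)-f'(E')|\leq C|E-E'||E'|^{-7/8}$. It follows that, for $E\geq-K$ and $E'\neq0$,
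$$\big|f(E)-f(E')-f'(E')(E-E')\big|\leq C\big(1+|E'|^{-7/8}\big)\frac{(E-E')^2}{E+K+1}.$$
For $E\leq1$ this is obtained by integration. For $E>1$ the left side vanishes unless $-K-1\leq E'\leq0$, in which case it is at most $C(E-E')$ and $E-E'\geq E$. The line $\{E'=0\}$ has $\mu$-measure zero, by~\eqref{eq:dos} if $j\geq1$ and trivially if $j=0$. The last term in~\eqref{eq:taylor} is thus bounded in absolute value by $C\int(1+|E'|^{-7/8})\,\rd\nu(E')$, where
$$\nu(I)=\iint_{I\times\R}\frac{(E-E')^2}{E+K+1}\,\rd\mu(E',E)=\|\1_I(H_j)BS\|_2^2.$$
By~\eqref{eq:HS},~\eqref{eq:factor} and~\eqref{eq:mollify}, we have $\nu(\R)\leq C\cG$. If $j=0$, then $\nu$ is supported in $[-K,-3/4]$. If $j\geq1$, the same three formulas combined with~\eqref{eq:dos} give $\nu(I)\leq C\cG|I|$. Since $|E'|^{-7/8}$ is integrable near $0$, the integral is $O(\cG)$ in both cases. This proves the first assertion in~\eqref{eq:goal}.

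\paragraph{Large momenta.}
Let $\Pi=\1_{(-\infty,0)}(H)$, $X=\chi_\infty\Pi$ and $\xi=1-\chi_\infty\in C_c^\infty(\R^d)$. We have $|\VTr\chi_\infty f(H)\chi_\infty|\leq C\|X\|_2^2$. The number $h=\VTr X^*HX$ is finite, since $\Pi$ involves finitely many bands of smooth Bloch functions. By~\eqref{eq:form} and the support condition on $\chi_\infty$,
$$h\geq(K+1)\|X\|_2^2,\qquad\text{and hence}\qquad\|S^{-1}X\|_2^2\leq2h.$$
Now $HX=XH-[Y-U,\xi]\Pi$ and $\VTr X^*XH\leq0$. The Cauchy-Schwarz inequality gives
$$h\leq\sqrt{2h}\,\big\|S[Y-U,\xi]\Pi\big\|_2.$$
By~\eqref{eq:HS} and~\eqref{eq:factor} we have $\|SY\xi\|_2^2=\|\xi YS\|_2^2\leq C\cG$. In addition, $\|S^{-1}\Pi\|^2\leq K+1$ and
$$\|[U,\xi]\|_2^2=\int_{\R^d}|\check\xi(y)|^2\fint|U(x+y)-U(x)|^2\,\rd x\,\rd y\leq C\cG.$$
We conclude that $\|X\|_2^2\leq h\leq C\cG$. This is the second assertion in~\eqref{eq:goal}, and the proof of Theorem~\ref{thm:sc} is complete.\qed

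\end{document}
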